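\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\title{Co-adapted couplings for degenerate diffusions:\\ neuron models and Kendall's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Relaxation to equilibrium for a degenerate diffusion, such as the stochastic Morris-Lecar neuron, is often proven by combining synchronous and mirror couplings in a way designed for the model. We ask whether such a design always exists, and find that this depends on the number of noises. With one Brownian motion, H\"ormander's condition suffices: two nearby copies of the process can be made to coalesce with high probability. This covers Morris-Lecar neurons with any number of ionic channels. With three Brownian motions, we exhibit a hypoelliptic diffusion whose copies, started from generic points, coalesce under no co-adapted coupling. This disproves a conjecture of Kendall (2007) on iterated integrals of Brownian motion. The conjecture also fails without time integrals, on a Carnot group of step three. As a consequence, there is a hypoelliptic diffusion on a compact manifold which contracts the Wasserstein distance exponentially fast, although no co-adapted coupling converges faster than polynomially.
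\end{abstract}

\section{Introduction}
\subsection{The model}

Herda, Monmarch\'e and Perthame \cite{HMP} studied the voltage-conductance process
\begin{equation}\label{eq:ML}
\left\{\begin{array}{rcl}
\dd v_t&=&\big[g_L(V_L-v_t)+g_t(V_E-v_t)\big]\dd t\,,\\
\dd g_t&=&\gamma\big(G(v_t)-g_t\big)\dd t+\sqrt2\,a\,\dd B_t+\dd L_t\,,
\end{array}\right.
\end{equation}
where $L$ reflects $g$ at $0$. They obtained a Wasserstein contraction by driving two copies with equal or opposite Brownian increments, according to the current state. Related constructions exist for the Langevin process \cite{EGZ} and for FitzHugh-Nagumo neurons \cite{CLB}; see also \cite{Mon}. In all these works the noise is one bracket away from the other variables, and the coupling is fitted to the equation. The authors of \cite{HMP} expect the method to reach richer neuron models. Our purpose is to find out how far it can go.

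We consider on $\R^d$, or on a manifold, the Stratonovich equation
\begin{equation}\label{eq:SDE}
\dd X_t=V_0(X_t)\,\dd t+\sum_{k=1}^m V_k(X_t)\circ\dd B^k_t\,,
\end{equation}
with smooth vector fields, and we denote by $(P_t)_{t\geqslant0}$ its semigroup. Set $[V,W]=DW\,V-DV\,W$. Let $\mathcal V$ be the smallest family of vector fields which contains $V_1,\dots,V_m$ and is stable under $W\mapsto[V_k,W]$ for $0\leqslant k\leqslant m$. We call $x$ a \emph{H\"ormander point} if $\{W(x),\,W\in\mathcal V\}$ spans the tangent space. When all points are H\"ormander points and there is no explosion, $P_t$ has a smooth density for $t>0$ \cite{IK}. In that case $x\mapsto\delta_xP_t$ is continuous in total variation.

A \emph{co-adapted coupling} is a pair $(X,X')$ of solutions of \eqref{eq:SDE} whose driving noises $B,B'$ are Brownian motions for one common filtration. In words, the correlation of the noises may depend on the whole past, but not on the future. The couplings of \cite{HMP,EGZ,CLB} are of this kind. The \emph{coalescence time} is $\tau=\inf\{t\geqslant0,\ X_t=X'_t\}$, and the coupling is \emph{successful} if $\tau<\infty$ almost surely.

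The existence of successful co-adapted couplings for hypoelliptic diffusions was first studied by Ben Arous, Cranston and Kendall \cite{BCK}, who treated $(B,\int B\,\dd t)$ and the Heisenberg group. Kendall and Price \cite{KP} coupled $B$ with any number of its repeated time integrals. Kendall \cite{K07} coupled an $m$-dimensional Brownian motion with all its L\'evy areas. He conjectured there that \emph{a successful co-adapted coupling exists for Brownian motion together with any finite set of its iterated path and time integrals, provided that the initial conditions are algebraically compatible}. Banerjee and Kendall \cite{BK18} confirmed this for polynomial Stratonovich integrals of a planar Brownian motion. It is also known that co-adapted couplings can be quantitatively worse than general ones \cite{BK16,BGM,BJ}. To our knowledge, the conjecture has remained open, and no construction was available under H\"ormander's condition alone, even for $m=1$.

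\medskip

Section~\ref{sec:results} contains the statements, and Section~\ref{sec:proofs} their proofs. In Section~\ref{sec:neurons} we return to neuron models.

\subsection{Main results}\label{sec:results}

The first result says that with a single noise, as in \eqref{eq:ML}, the two couplings used in \cite{HMP} are always enough.

\begin{theorem}[One noise: coalescence]\label{thm:one}
Let $m=1$ and let $x_*$ be a H\"ormander point. Every neighbourhood of $x_*$ contains a ball $\mathrm B(x_*,2r)$ with the following property, for some $C,\kappa>0$. For all $x,x'\in\mathrm B(x_*,r)$ there is a co-adapted coupling starting from $(x,x')$, with $\dd B'_t=\pm\dd B_t$ at all times, such that
\[
\Pp\Big(\tau\leqslant C|x-x'|^\kappa\ \text{ and }\ X_t,X'_t\in\mathrm B(x_*,2r)\text{ for all }t\leqslant\tau\Big)\geqslant1-C|x-x'|^\kappa\,.
\]
\end{theorem}

The statement is local, so it also applies to processes reflected away from $x_*$. It settles the scalar case of Kendall's conjecture. To state this, let $\mathbb G_n$ be the free nilpotent group of step $n$ on two letters $e_0,e_1$, seen inside the truncated tensor algebra. The coordinates of the solution of $\dd S_t=S_t(e_0\,\dd t+e_1\circ\dd B_t)$ are all the iterated integrals of $(t,B_t)$ of order at most $n$. Two initial conditions are compatible when they lie in $\mathbb G_n$ and have the same coordinate on $e_0$, which is the time.

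\begin{corollary}\label{cor:kendall}
For all $n$ and all compatible initial conditions, $S$ admits a successful co-adapted coupling.
\end{corollary}

With three noises the situation is different. Write $(y\otimes g)_{ij}=y_ig_j$. For $X=(g,Y,Z)$, with $g,Y\in\R^m$ and $Z$ a symmetric $m\times m$ matrix, consider
\begin{equation}\label{eq:counter}
\left\{\begin{array}{rcl}
\dd g_t&=&f_0(g_t,Y_t,Z_t)\,\dd t+\dd B_t\,,\\
\dd Y_t&=&\big[g_t+f_1(Y_t,Z_t)\big]\dd t\,,\\
\dd Z_t&=&\big[g_t\otimes g_t+f_2(Y_t,Z_t)\big]\dd t\,.
\end{array}\right.
\end{equation}
We assume that the $f_i$ are smooth and that there is no explosion. Modulo the noise directions, the brackets $[V_l,[V_k,V_0]]$ give all the directions of $Z$, and then the $[V_k,V_0]$ give those of $Y$. So all points are H\"ormander points. For $x=(g,Y,Z)$ and $x'=(g',Y',Z')$, set
\begin{equation}\label{eq:M}
M(x,x')=(Y-Y')\otimes g+g'\otimes(Y-Y')-(Z-Z')\,.
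\end{equation}
This matrix vanishes when $x=x'$. It is non-zero on a dense open set of pairs, which contains the pairs that differ only in $Z$.

\begin{theorem}[Three noises: no coalescence]\label{thm:three}
Assume either that $m\geqslant3$ and $f_0,f_1,f_2$ vanish, or that $m\geqslant4$. If $M(x,x')\neq0$, then every co-adapted coupling of \eqref{eq:counter} starting from $(x,x')$ satisfies $\tau=\infty$ almost surely.
\end{theorem}

When the $f_i$ vanish, the process is
\[
\Big(B_t\,,\ \int_0^tB_s\,\dd s\,,\ \int_0^tB_s\otimes B_s\,\dd s\Big)\,,
\]
a finite family of linear combinations of iterated integrals. It is invariant under the scaling $(t,g,Y,Z)\mapsto(\lambda^2t,\lambda g,\lambda^3Y,\lambda^4Z)$. The continuity of $x\mapsto\delta_xP_1$ at $0$ then gives $\|\delta_xP_t-\delta_{x'}P_t\|_{TV}\to0$ as $t\to\infty$, for all $x,x'$. Hence a successful coupling exists if one is allowed to look into the future \cite{Thorisson}, and no algebraic relation separates $x$ from $x'$. \emph{Kendall's conjecture is therefore false in every dimension $m\geqslant3$.}

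One could hope to save the conjecture by excluding time integrals, that is, for Brownian motions on Carnot groups. This fails as well. Let $\mathcal A$ be the algebra of non-commutative polynomials in $e_1,\dots,e_m$, in which all words with a repeated letter and all words of length more than $3$ are set to zero (as in Milnor's work on links \cite{Milnor}). The remaining words form an orthonormal basis. Let $\mathbb G\subset\mathcal A$ be the Carnot group generated by the elements $1+te_k$, $t\in\R$. Its Brownian motion solves
\begin{equation}\label{eq:carnot}
\dd X_t=X_t\sum_{k=1}^me_k\circ\dd B^k_t\,.
\end{equation}
Its coordinates are the iterated integrals of $B$ of order at most $3$ with distinct indices. For $D\in\mathbb G\setminus\{1\}$, with homogeneous parts $D_0=1,D_1,D_2,D_3$, let $p(D)>0$ be the solution of
\begin{equation}\label{eq:p}
|D_1|^2p+|D_2|^2p^2+|D_3|^2p^3=1\,.
\end{equation}
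Notice that $p(D)\to\infty$ as $D\to1$.

\begin{theorem}[No drift: no coalescence]\label{thm:carnot}
Let $m\geqslant150$. For every co-adapted coupling of \eqref{eq:carnot} starting from two distinct points, $p(X_t^{-1}X'_t)$ is a supermartingale. In particular, almost surely, $X_t^{-1}X'_t$ stays bounded away from $1$.
\end{theorem}

Here again the total variation distance tends to $0$, by scaling. The step $3$ cannot be lowered, in view of \cite{K07}. By projection, the conjecture also fails on the free Carnot groups of step at least $3$ and rank at least $150$.

Theorem~\ref{thm:carnot} limits the coupling method even when the aim is only a Wasserstein contraction. The Lie algebra of $\mathbb G$ has rational structure constants, so $\mathbb G$ has a discrete subgroup $\Gamma$ such that $\Gamma\backslash\mathbb G$ is compact \cite[Theorem 2.12]{Rag}. Equation \eqref{eq:carnot} passes to this quotient. We endow the quotient with a Riemannian distance $\mathrm{dist}$, and write $\mathcal W_1$ for the associated Wasserstein distance.

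\begin{corollary}[A contraction out of reach of couplings]\label{cor:nil}
Let $m\geqslant150$. There are $C,\lambda>0$ such that, for all probability measures $\nu,\mu$ on $\Gamma\backslash\mathbb G$ and all $t\geqslant0$,
\[
\mathcal W_1(\nu P_t,\mu P_t)\leqslant Ce^{-\lambda t}\,\mathcal W_1(\nu,\mu)\,.
\]
However, for all $x\neq x'$ there is $c>0$ such that every co-adapted coupling starting from $(x,x')$ satisfies, for all $t\geqslant0$,
\[
\E\big[\mathrm{dist}(X_t,X'_t)\big]\geqslant c\,(1+t)^{-3/2}\,.
\]
\end{corollary}

So, for this process, no co-adapted coupling can contract at an exponential rate a modified distance equivalent to $\mathrm{dist}$, which is the scheme of proof of \cite{HMP,EGZ}.

\section{Proofs}\label{sec:proofs}

\subsection{The couplings}\label{sec:couplings}

By the Kunita-Watanabe inequality, any co-adapted coupling satisfies
\[
\dd\langle B^k,B'^l\rangle_t=J_{kl}(t)\,\dd t\,,
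\]
where $J$ is a progressively measurable matrix with operator norm at most $1$. The negative results use nothing else.

For the positive result, $m=1$ and $J=\pm1$. A \emph{move} starting from $(x,x')$ consists of a predictable sign $s_t\in\{-1,1\}$ and a bounded stopping time $\theta$, its \emph{duration}, both for the filtration of $B$. The process $X$ is driven by $B$, and $X'$ by $B'=\int s\,\dd B$, which is a Brownian motion by L\'evy's theorem. The sign $+1$ is the \emph{synchronous} coupling and the sign $-1$ is the \emph{mirror} coupling. We write $\Delta_t=X'_t-X_t$.

All the moves below are given by explicit rules, which are Borel in their parameters. They can thus be concatenated, by the strong Markov property. If at some stage the conditions required to start the next move are not met, the concatenation stops and counts as a failure.

\subsection{One noise: proof of Theorem~\ref{thm:one}}

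Alternating synchronous and mirror phases goes back to \cite{BCK,KP}. We organize the phases like the commutator manoeuvres of control theory. To displace $\Delta$ along a bracket of $W$, we displace it by a large amount along $W$, let the common noise act, and undo the displacement.

Since the statement is local, we may assume that $V_0,V_1$ are bounded on $\R^d$ with all their derivatives. The same then holds for all the fields in $\mathcal V$. For $h\in(0,1]$, we write $O(b)$ for a process whose supremum over $[0,h]$ has $L^q$ norm at most $C_qb$ for every $q<\infty$, with $C_q$ independent of $h$ and of the starting points. For instance,
\begin{equation}\label{eq:first}
X_t=x+B_tV_1(x)+O(h)\,.
\end{equation}
For $W\in\mathcal V$, set $W_0=[V_0,W]$, $W_1=[V_1,W]$ and $W_{11}=[V_1,W_1]$.

\begin{lemma}\label{lem:sync}
Let $\Phi_t$ be the Jacobian matrix at $x$ of the stochastic flow. Under the synchronous coupling, $\Delta_t=\Phi_t\Delta_0+O(|\Delta_0|^2)$ and $\Phi_t=\mathrm{Id}+O(h^{1/2})$. Moreover, for $W\in\mathcal V$,
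\begin{equation}\label{eq:transport}
\Phi_tW(x)=\Big(W-B_tW_1+\tfrac12B_t^2W_{11}\Big)(X_t)-t\,W_0(x)+O(h^{3/2})\,.
\end{equation}
\end{lemma}

\begin{proof}
The first two estimates are standard for smooth flows \cite{Kunita}. The process $W^\sharp_t=\Phi_t^{-1}W(X_t)$ satisfies the identity
\[
\dd W^\sharp_t=(W_0)^\sharp_t\,\dd t+(W_1)^\sharp_t\circ\dd B_t\,,
\]
familiar from the probabilistic proof of H\"ormander's theorem \cite{Hairer}. Iterating it and using the Burkholder-Davis-Gundy inequality,
\begin{align*}
W^\sharp_t&=\Big(W+B_tW_1+\tfrac12B_t^2W_{11}+tW_0\Big)(x)+O(h^{3/2})\,,\\
(W_1)^\sharp_t&=\big(W_1+B_tW_{11}\big)(x)+O(h)\,,\\
(W_{11})^\sharp_t&=W_{11}(x)+O(h^{1/2})\,.
\end{align*}
Hence $W^\sharp_t-B_t(W_1)^\sharp_t+\frac12B_t^2(W_{11})^\sharp_t=W(x)+tW_0(x)+O(h^{3/2})$. Multiplying by $\Phi_t$ gives \eqref{eq:transport}.
\end{proof}

We say that a finite family $(W^1,\dots,W^n)$ of elements of $\mathcal V$ is \emph{steerable} if there is $A\geqslant1$ such that the following holds for all small enough $h>0$ and all $\delta\in(0,h^A]$. Whenever $|x'-x|\leqslant\delta$ and $c\in[-\delta,\delta]^n$, there is a move starting from $(x,x')$ with
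\begin{equation}\label{eq:steer}
\theta\leqslant h\,,\qquad\Pp\Big(\Big|\Delta_\theta-\Delta_0-\sum_{i=1}^nc_iW^i(x)\Big|>h\delta\Big)\leqslant h\,.
\end{equation}
We say that this move \emph{adds $\sum c_iW^i$ with parameters $(h,\delta)$}. To prove steerability, it is enough to obtain \eqref{eq:steer} with the three occurrences of $h$ replaced by $Ch^b$, for some $C,b>0$. Indeed, one then substitutes $h^{2/b}$ for $h$ and increases $A$.

\begin{proposition}\label{prop:steer}
Every finite family of elements of $\mathcal V$ is steerable.
\end{proposition}

\begin{proof}
The constants $C,K$ below depend only on the vector fields involved.

\medskip\noindent\emph{Step 1: if each $W^i$ is steerable, so is the family.} Let $A$ be an exponent valid for all the $W^i$, let $K=2+\sum_i\|W^i\|_\infty$, and assume $\delta\leqslant h^{A+1}$. We add $c_1W^1,\dots,c_nW^n$ one after the other, with parameters $(h,K\delta)$. For small $h$, as long as no move has failed, $|\Delta|\leqslant K\delta$ at the start of each move, as required. The total duration is at most $nh$. During this time $|X_t-x|\leqslant h^{1/3}$, outside an event of probability $Ch^{1/3}$. So the total error is at most $Ch^{1/3}\delta$, outside an event of probability $Ch^{1/3}$.

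\medskip\noindent\emph{Step 2: $V_1$ is steerable.} Let $\delta\leqslant h$. We use the mirror coupling until $B$ hits $-c/2$, or until time $\delta^{3/2}$ if this comes first. By the reflection principle, the probability that $B$ does not hit a level $b$ before time $T$ is at most $|b|/\sqrt T$. Here it is thus at most $\delta^{1/4}$. Applying \eqref{eq:first} to $X$ and $X'$ on $[0,\delta^{3/2}]$,
\[
\Delta_t=\Delta_0-2B_tV_1(x)+O(\delta^{3/2})\,.
\]
By Chebyshev's inequality, the error is at most $\delta^{5/4}\leqslant h^{1/4}\delta$, outside an event of probability $Ch^{1/4}$.

\medskip\noindent\emph{Step 3: a manoeuvre.} Let $W$ be steerable. Assume $\delta\leqslant h^{3A+2}$, where $A$ is large enough to be valid for all the steerable families used below. Let $U\in\R$ with $|U|\leqslant\delta/h$.

First, we add $UW$ with parameters $(h^3,\delta/h)$, and call $x_1$ the resulting position of $X$. Outside an event of probability $Ch^{1/2}$, this move succeeds and $|x_1-x|\leqslant h^{5/4}$. The difference of the two processes is then
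\[
\Delta_0+UW(x_1)+r_1\,,\qquad|r_1|\leqslant Ch^{1/4}\delta\,.
\]
Second, we use the synchronous coupling during a stopping time $\sigma\leqslant h$. Let $\beta$ be the increment of $B$ over this phase and $x_2$ the final position of $X$. In Lemma~\ref{lem:sync}, the three error terms have sizes $\delta^2/h^2$, $h^{1/2}\delta$ and $|U|h^{3/2}$, all at most $h^{1/2}\delta$. Therefore, outside an event of probability $Ch^{1/2}$, the difference is now
\begin{equation}\label{eq:manoeuvre}
\Delta_0+U\Big(W-\beta W_1+\tfrac12\beta^2W_{11}\Big)(x_2)-U\sigma W_0(x_1)+r_2\,,\qquad|r_2|\leqslant Ch^{1/4}\delta\,,
\end{equation}
and moreover $|\beta|\leqslant1$ and $|x_2-x|\leqslant h^{1/4}$. In particular \eqref{eq:manoeuvre} has norm at most $K\delta/h$. A further move with parameters $(h^3,K\delta/h)$ is then allowed, and its error is at most $Kh^2\delta$.

\medskip\noindent\emph{Step 4: if $W$ is steerable, so is $W_1$.} In Step 3, take $U=-ch^{-2/3}$, and stop the synchronous phase when the increment of $B$ hits $h^{2/3}$, or after a time $h$. Outside an event of probability $h^{1/6}$, we have $\beta=h^{2/3}$, so that
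\[
-U\beta=c\,,\qquad|U|\beta^2\leqslant h^{2/3}\delta\,,\qquad|U|\sigma\leqslant h^{1/3}\delta\,.
\]
We finish by adding $-UW$ with parameters $(h^3,K\delta/h)$. The final difference is $\Delta_0+cW_1(x)$, up to an error $Ch^{1/4}\delta$ and outside an event of probability $Ch^{1/6}$. The total duration is at most $3h$.

\medskip\noindent\emph{Step 5: if $W$ is steerable, so is $W_0$.} By Step 4 applied twice and Step 1, the family $(W,W_1,W_{11})$ is steerable. In Step 3, take $U=-c/h$ and $\sigma=h$, so that $-U\sigma=c$. At the end of the synchronous phase the value of $\beta$ is known. We may thus add $-U(W-\beta W_1+\frac12\beta^2W_{11})$ with parameters $(h^3,K\delta/h)$. The final difference is $\Delta_0+cW_0(x)$, up to an error $Ch^{1/4}\delta$ and outside an event of probability $Ch^{1/2}$.

\medskip
By Steps 2, 4 and 5, each element of $\mathcal V$ is steerable. Step 1 concludes.
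\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Choose $W^1,\dots,W^d\in\mathcal V$ which form a basis at $x_*$, and let $A$ be the exponent of this family. There are $r>0$, as small as we wish, and $K\geqslant1$ such that, for $x\in\mathrm B(x_*,2r)$, any vector $z$ can be written $\sum c_iW^i(x)$ with $|c_i|\leqslant K|z|$. Set $\kappa=1/(2A)$.

Suppose that $x\in\mathrm B(x_*,2r)$ and $|x'-x|\leqslant\delta$, with $\delta$ small. We add $x-x'$ with parameters $\big((K\delta)^{1/A},K\delta\big)$. This takes a time at most $\delta^\kappa$. With probability at least $1-\delta^\kappa$, the new distance is at most $(K\delta)^{1+1/A}\leqslant\delta^{1+\kappa}$.

Now let $x,x'\in\mathrm B(x_*,r)$ and $\delta_0=|x-x'|$. We may assume that $\delta_0$ is small, by increasing $C$. We repeat the previous move with $\delta_n=\delta_0^{(1+\kappa)^n}$, $n\geqslant0$, as long as no move has failed and both processes have stayed in $\mathrm B(x_*,2r)$. Afterwards we use the synchronous coupling. The total duration of the moves, and the probability that one of them fails, are both at most $\sum_n\delta_n^\kappa\leqslant2\delta_0^\kappa$. The probability that $X$ or $X'$ leaves $\mathrm B(x_*,2r)$ before time $2\delta_0^\kappa$ is at most $C\delta_0^\kappa$, by Doob's inequality. Outside these events, $\Delta$ tends to $0$ along an increasing sequence of times bounded by $2\delta_0^\kappa$. By continuity, $\tau\leqslant2\delta_0^\kappa$.
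\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kendall}]
Let $t_0$ be the common coordinate on $e_0$. Let $\mathbb H$ be the subgroup of $\mathbb G_n$ on which this coordinate vanishes. Its Lie algebra $\mathfrak h$ is the ideal generated by $e_1$. The process $X_t=\exp(-(t_0+t)e_0)S_t$ lives in $\mathbb H$ and solves \eqref{eq:SDE} with
\[
V_0(X)=Xe_0-e_0X\,,\qquad V_1(X)=Xe_1\,.
\]
For $w\in\mathfrak h$ and $k\in\{0,1\}$, the bracket of $V_k$ with $X\mapsto Xw$ is $X\mapsto X[e_k,w]$. So $1$ is a H\"ormander point.

The equation is invariant under the dilations $e_0\mapsto\lambda^2e_0$, $e_1\mapsto\lambda e_1$, $t\mapsto\lambda^2t$. For small $\lambda$, they send any given pair of points arbitrarily close to $1$. By Theorem~\ref{thm:one}, from any pair there is thus an attempt of finite duration which leads to coalescence with probability at least $1/2$. We repeat such attempts until one succeeds.
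\end{proof}

\subsection{Three noises: proof of Theorem~\ref{thm:three}}

Step 4 above waits for a scalar Brownian motion to hit a prescribed point. With several noises, it would have to wait for a multidimensional one. The matrix \eqref{eq:M} turns this remark into an obstruction which holds for all couplings at once.

Set $y_t=Y_t-Y'_t$ and $M_t=M(X_t,X'_t)$. The process $y$ has finite variation, and
\[
(g-g')\otimes g+g'\otimes(g-g')=g\otimes g-g'\otimes g'\,.
\]
Therefore
\begin{equation}\label{eq:dM}
\dd M_t=y_t\otimes\dd B_t+\dd B'_t\otimes y_t+R_t\,\dd t\,,
\end{equation}
where, with primes denoting evaluation at $X'$,
\[
R=y\otimes f_0+f_0'\otimes y+(f_1-f_1')\otimes g+g'\otimes(f_1-f_1')-(f_2-f_2')\,.
\]
We use the Frobenius norm on matrices. Recall that $f_1,f_2$ depend only on $(Y,Z)$, and notice that $|Z-Z'|\leqslant|M|+(|g|+|g'|)|y|$. Hence
\begin{equation}\label{eq:R}
|R_t|\leqslant K_t\big(|y_t|+|M_t|\big)\,,
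\end{equation}
where $K$ is almost surely bounded on bounded time intervals. If the $f_i$ vanish, we can take $K=0$.

Let $\Sigma=\left(\begin{smallmatrix}I&J\\J^T&I\end{smallmatrix}\right)$ be the covariance rate of $(B,B')$, so that $0\leqslant\Sigma\leqslant2I$. The martingale part of \eqref{eq:dM} has total variance rate
\[
T=2m|y|^2+2\,y\cdot Jy\,.
\]
Its variance rate in the direction of a matrix $\Theta$ with $|\Theta|=1$ is
\[
Q(\Theta)=\omega\cdot\Sigma\omega\,,\qquad\omega=(\Theta^Ty,\Theta y)\in\R^{2m}\,.
\]
The next lemma shows that, whatever the coupling, no direction carries more than half of the variance.

\begin{lemma}\label{lem:iso}
For all $y$, all $J$ with operator norm at most $1$ and all $\Theta$ with $|\Theta|=1$,
\[
T-2Q(\Theta)\geqslant2(m-3)|y|^2\,.
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume $|y|=1$. Set $n=(y,y)/\sqrt2$ and $\vartheta=y\cdot\Theta y$. Then $\omega=\sqrt2\,\vartheta\,n+\nu$ with $\nu\perp n$. In an orthonormal basis whose first vector is $y$, the coordinates of $\nu$ are the off-diagonal entries of the first row and of the first column of $\Theta$. Hence $\vartheta^2+|\nu|^2\leqslant1$.

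Let $z\in\R^{2m}$ be a unit vector and $\xi=\Sigma^{1/2}z$. By the Cauchy-Schwarz inequality,
\[
(\xi\cdot\omega)^2\leqslant2(\xi\cdot n)^2+\big(|\xi|^2-(\xi\cdot n)^2\big)=|\xi|^2+(z\cdot\Sigma^{1/2}n)^2\leqslant2+n\cdot\Sigma n\,.
\]
Taking the supremum over $z$ gives $Q(\Theta)\leqslant2+n\cdot\Sigma n=3+y\cdot Jy$. Since $T=2m+2\,y\cdot Jy$, the lemma follows.
\end{proof}

We conclude with the classical argument showing that planar Brownian motion avoids points. Let $\zeta$ be the first time at which $M$ vanishes, so that $0<\zeta\leqslant\tau$. By It\^o's formula, for $t<\zeta$,
\[
\ln|M_t|=\ln|M_0|+N_t+\int_0^tb_s\,\dd s\,,\qquad b=\frac{\langle M,R\rangle}{|M|^2}+\frac{T-2Q(M/|M|)}{2|M|^2}\,,
\]
where $N$ is a continuous local martingale on $[0,\zeta)$. By \eqref{eq:R} and Lemma~\ref{lem:iso},
\[
b\geqslant-K-K\frac{|y|}{|M|}+(m-3)\frac{|y|^2}{|M|^2}\,.
\]
If $m\geqslant3$ and $K=0$, this gives $b\geqslant0$. If $m\geqslant4$, it gives $b\geqslant-K-K^2/4$. In both cases, on the event $\{\zeta<\infty\}$, we must have $N_t\to-\infty$ as $t\uparrow\zeta$. But $N$ is a time-changed Brownian motion, so almost surely it either converges or oscillates between $-\infty$ and $+\infty$ \cite[Chapter V]{RY}. Thus $\zeta=\infty$ almost surely, which proves Theorem~\ref{thm:three}.

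\subsection{No drift: proof of Theorem~\ref{thm:carnot}}

Without time integrals, the correlation $J$ creates drift terms, so that the analogue of $M$ is not a martingale. We show that in high dimension these terms are dominated by the noise.

\begin{proof}[Proof of Theorem~\ref{thm:carnot}]
Write $\dd B=\sum_ke_k\,\dd B^k$ and $D=X^{-1}X'$. Since $e_k^2=0$, the equations $\dd X'=X'\dd B'$ and $\dd(X^{-1})=-\dd B\,X^{-1}$ hold in the It\^o sense. Since $e_kDe_k=0$ as well,
\begin{equation}\label{eq:dD}
\dd D=-\dd B\,D+D\,\dd B'-\sum_{k,l}(J-I)_{kl}\,e_kDe_l\,\dd t\,.
\end{equation}
Set $q_n=|D_n|^2$, so that $q_0=1$, and $s=2\,\mathrm{tr}(I-J)\geqslant0$. For $n=1,2,3$, write $\dd q_n=\beta_n\,\dd t+\dd N_n$, where $N_n$ is a local martingale. We claim that
\begin{equation}\label{eq:q}
\left\{\begin{array}{ll}
\beta_1=s\,,&\\[2pt]
\beta_n\geqslant(2m-8)\,q_{n-1}-2\sqrt{s\,q_nq_{n-2}}&\text{ for }n=2,3\,,\\[2pt]
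\dd\langle N_n\rangle\leqslant16\,q_nq_{n-1}\,\dd t&\text{ for }n=1,2,3\,.
\end{array}\right.
\end{equation}
The first line holds because $\dd D_1=\dd B'-\dd B$.

For the second line, the Frobenius norm of $J-I$ satisfies $|J-I|^2\leqslant2m-2\,\mathrm{tr}J=s$. So the drift of $D_n$ in \eqref{eq:dD} has norm at most $\sqrt{s\,q_{n-2}}$. The total variance rate of $D_n$ is
\[
2(m-n+1)\,q_{n-1}-2\sum_{k,l}J_{kl}\,\langle e_kD_{n-1},D_{n-1}e_l\rangle\,.
\]
Denote by $D^k$ and $D^{kl}$ the coordinates of $D$, with $D^{kk}=0$. The last sum equals
\[
\sum_{k\neq l}J_{kl}D^kD^l\quad\text{ if }n=2\,,\qquad\qquad\sum_j\sum_{k\neq l}J_{kl}D^{kj}D^{jl}\quad\text{ if }n=3\,.
\]
The matrix $J$ with its diagonal removed has operator norm at most $2$. So in both cases the sum is at most $2q_{n-1}$ in absolute value, and the second line follows.

For the third line, the Cauchy-Schwarz inequality gives $\sum_k\langle D_n,e_kD_{n-1}\rangle^2\leqslant q_nq_{n-1}$, and the same holds with $D_{n-1}e_k$. It remains to use that $\dd N_n=2\langle D_n,-\dd B\,D_{n-1}+D_{n-1}\dd B'\rangle$.

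\medskip

By the implicit function theorem, the solution $p$ of \eqref{eq:p} is a smooth function of $(q_1,q_2,q_3)\neq0$. We show that its drift is non-positive. For $\lambda>0$, multiply $q_n$ by $\lambda^n$, $\beta_n$ by $\lambda^{n-1}$ and the covariation rate of $(N_n,N_k)$ by $\lambda^{n+k-1}$. This preserves \eqref{eq:q}, divides $p$ by $\lambda$ and divides its drift by $\lambda^2$. So it suffices to consider a point where $p=1$, that is, where $q_1+q_2+q_3=1$.

At such a point, set $\mu=q_1+2q_2+3q_3\in[1,3]$ and $\eta=q_1+q_2$. Differentiating \eqref{eq:p},
\[
\partial_np=-\frac1\mu\,,\qquad\partial_n\partial_kp=\frac{n+k}{\mu^2}-\frac{2q_2+6q_3}{\mu^3}\,.
\]
The last fraction is non-negative and does not depend on $(n,k)$, so its contribution to It\^o's formula is non-positive. By \eqref{eq:q}, all the covariation rates of $N_1,N_2,N_3$ are bounded by $16\eta$ in absolute value. Since $\frac12\sum_{n,k}(n+k)=18$, the drift of $p$ is at most
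\[
-\frac1\mu\sum_n\beta_n+\frac{288\,\eta}{\mu^2}\ \leqslant\ \frac1\mu\Big(288\,\eta-\sum_n\beta_n\Big)\,.
\]
On the other hand, by \eqref{eq:q},
\[
\sum_n\beta_n\geqslant s+(2m-8)\eta-2\sqrt s\,\big(\sqrt{q_1}+\sqrt{q_2}\big)\geqslant(2m-10)\,\eta\,.
\]
The drift is thus non-positive when $m\geqslant150$.

Stopping the process when $p$ reaches a level $K$, we get $\Pp(\sup_tp(D_t)\geqslant K)\leqslant p(D_0)/K$. So $p(D_t)$ is almost surely bounded. It is a non-negative local supermartingale, hence a supermartingale.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nil}]
The quotient is compact and connected, and the noise fields generate its tangent bundle. Hence $P_1$ has a smooth and positive density \cite{IK,Bony}. By smoothness, $\|\delta_xP_1-\delta_{x'}P_1\|_{TV}\leqslant C\,\mathrm{dist}(x,x')$. By positivity and Doeblin's theorem, the total variation distance then decays exponentially. This proves the contraction for $t\geqslant1$. For $t\leqslant1$, it follows from the synchronous coupling.

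For the lower bound, we may assume that $\mathrm{dist}$ comes from a left-invariant Riemannian distance $d_{\mathbb G}$. Lift $X,X'$ to solutions $\tilde X,\tilde X'$ of \eqref{eq:carnot}. For $\gamma\in\Gamma$, the process $D^{(\gamma)}=\tilde X^{-1}\gamma\tilde X'$ solves \eqref{eq:dD}, and
\[
\mathrm{dist}(X,X')=\min_{\gamma\in\Gamma}d_{\mathbb G}(1,D^{(\gamma)})\,.
\]
By compactness of the quotient, there is $p_1\geqslant1$ such that at any time at most one $\gamma$ satisfies $p(D^{(\gamma)})\geqslant p_1/2$. Let $\psi\geqslant0$ be a smooth function with $\psi=0$ on $[0,p_1/2]$ and $\psi(p)=p$ for $p\geqslant p_1$. Set
\[
\Psi_t=\sum_{\gamma\in\Gamma}\psi\big(p(D_t^{(\gamma)})\big)\,.
\]
When one of the $p(D^{(\gamma)})$ exceeds $p_1$, the drift of $\Psi$ is non-positive, by the previous proof. Otherwise it is bounded uniformly in $J$, because $\{p_1/2\leqslant p\leqslant p_1\}$ is compact. By localization and Fatou's lemma, $\E[\Psi_t]\leqslant\Psi_0+Ct$.

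By \eqref{eq:p}, some $n\leqslant3$ satisfies $|D_n|^2\geqslant p(D)^{-n}/3$, so that $d_{\mathbb G}(1,D)\geqslant c\min\big(1,p(D)^{-3/2}\big)$. Since $p(D^{(\gamma)}_t)\leqslant p_1+\Psi_t$ for all $\gamma$, we obtain $\mathrm{dist}(X_t,X'_t)\geqslant c\,(p_1+\Psi_t)^{-3/2}$. Jensen's inequality concludes.
\end{proof}

\section{Neuron models}\label{sec:neurons}

\subsection{A neuron with several ionic channels}

We add to \eqref{eq:ML} any number $I$ of noiseless channels with voltage-dependent rates, as in the general Morris-Lecar formalism recalled in \cite{HMP}:
\begin{equation}\label{eq:MLfull}
\left\{\begin{array}{rcl}
\dd v_t&=&\big[\mathcal I(v_t,h_t)+g_t(V_E-v_t)\big]\dd t\,,\\
\dd g_t&=&\gamma\big(G(v_t)-g_t\big)\dd t+\sqrt2\,a\,\dd B_t+\dd L_t\,,\\
\dd h^k_t&=&\lambda_k(v_t)\big(G_k(v_t)-h^k_t\big)\dd t\,,\qquad1\leqslant k\leqslant I\,,
\end{array}\right.
\end{equation}
with
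\[
\mathcal I(v,h)=g_L(V_L-v)+\sum_{k=1}^Ih^k(E_k-v)\,.
\]
Here $a,\gamma,g_L>0$. The functions $\lambda_k$ are smooth and positive, and $G,G_k$ are smooth with values in $(0,G_M)$. Let $E_-$ and $E_+$ be the smallest and the largest of $V_L,E_1,\dots,E_I$, and assume $E_+<V_E$. The state space is $[E_-,V_E]\times\R_+\times[0,G_M]^I$.

\begin{theorem}[Coupling for general Morris-Lecar neurons]\label{thm:ML}
Assume that, for some $v_*\in(E_+,V_E)$, the numbers $\lambda_k(v_*)$ are distinct and the numbers $G_k'(v_*)$ are non-zero. There are $C,\lambda>0$ such that, from any two initial states, some co-adapted coupling of \eqref{eq:MLfull} satisfies, for all $t\geqslant0$,
\[
\Pp(\tau>t)+\E\big[|X_t-X'_t|\big]\leqslant C\big(1+g_0^2+g_0'^2\big)e^{-\lambda t}\,.
\]
\end{theorem}

For related models, ergodicity has been obtained from H\"ormander's condition and Harris recurrence \cite{HLT}. What Theorem~\ref{thm:ML} adds is that the convergence is achieved by a co-adapted coupling.

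\begin{proof}
\emph{A H\"ormander point.} Let $x_*=(v_*,g_*,h_*)$, where $h_*^k=G_k(v_*)$ and $g_*=-\mathcal I(v_*,h_*)/(V_E-v_*)>0$. The noise field $V_1$ is constant, and $V_0(x_*)=cV_1$ for some $c\in\R$. Set $\mathsf A=DV_0(x_*)$. Bracketing $V_1$ repeatedly with $V_0-cV_1$, which vanishes at $x_*$, produces the vectors $(-\mathsf A)^nV_1$ at $x_*$.

If these vectors did not span the space, then $\mathsf A$ would have a complex left eigenvector $(\ell_v,\ell_g,\ell_1,\dots,\ell_I)$ with $\ell_g=0$. The column of $g$ gives $\ell_v(V_E-v_*)=0$, so $\ell_v=0$. The columns of $h$ then show that at most one $\ell_k$ is non-zero, because the $\lambda_k(v_*)$ are distinct. Finally, the column of $v$ gives $\sum_k\ell_k\lambda_k(v_*)G_k'(v_*)=0$. So the eigenvector vanishes, a contradiction.

By Theorem~\ref{thm:one}, there is thus an open ball $\mathcal O$ around $x_*$ such that two copies started in $\mathcal O$ can be made to coalesce before time $1$ with probability at least $1/2$.

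\medskip\noindent\emph{Reaching $\mathcal O$.} Regard $g$ as a control, and use the Lipschitz feedback
\[
g=\frac{\big(-\mathcal I(v,h)\big)_++(v_*-v)_+}{V_E-v_*}\geqslant0\,.
\]
For $v<v_*$ it gives $\dot v\geqslant v_*-v$. For $v\geqslant v_*$ we have $\mathcal I\leqslant-g_L(v_*-V_L)<0$, and it gives $\dot v=\mathcal I\,(v-v_*)/(V_E-v_*)$. So $v\to v_*$, then $h\to h_*$ and $g\to g_*$, uniformly in the initial state. In particular, all controlled trajectories lie in $\mathcal O$ at some common time $T$.

Any initial conductance can be joined to the feedback value in an arbitrarily short time, with an arbitrarily small effect on $(v,h)$. Any continuous non-negative path for $g$ is produced by a continuous driving path, with $L=0$. Moreover, the solution of \eqref{eq:MLfull} depends continuously on the initial state and on the driving path. Since the Wiener measure has full support, $x\mapsto P_T(x,\mathcal O)$ is positive and lower semicontinuous. It is therefore bounded below on $\{g\leqslant R\}$, for each $R$.

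\medskip\noindent\emph{Iteration.} Divide time into blocks of length $T+1$. In each block, run the two copies independently during a time $T$. If both are then in $\mathcal O$, use the coupling of Theorem~\ref{thm:one} during the remaining unit of time, and otherwise the synchronous one. Keep the copies together once they have met.

Set $\mathcal U=1+g^2+g'^2$. By It\^o's formula, $\E[\mathcal U_t]\leqslant e^{-\gamma t}\mathcal U_0+C$ for any co-adapted coupling. From $\{\mathcal U\leqslant R\}$, the copies coalesce within one block with probability at least $c_R>0$. We conclude as in \cite{HM}, by choosing $R$ large and then $\eps>0$ small. The expectation of $(1+\eps\,\mathcal U)\mathbf 1_{X\neq X'}$ is then multiplied by at most a fixed factor less than $1$ over each block. On $\{\mathcal U>R\}$ this is due to the decay of $\mathcal U$, and on $\{\mathcal U\leqslant R\}$ to coalescence. This quantity controls both $\mathbf 1_{X\neq X'}$ and $|X-X'|$.
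\end{proof}

\subsection{A network with several noisy inputs}

The obstruction of Theorem~\ref{thm:three} already occurs in conductance-based networks. Consider $m\geqslant4$ noisy gating variables $g^1,\dots,g^m\in\R$. They drive neurons indexed by the integers $k\leqslant m$ and by the pairs $(k,l)$ with $k\leqslant l\leqslant m$, through the non-negative conductances
\[
c_k(g)=(1+g^k)^2\,,\qquad c_{(k,l)}(g)=(g^k+g^l)^2\,.
\]
Let $\mathbf v=(v^\alpha)_\alpha$ be the vector of voltages, all less than $V_E$, and let $G_1,\dots,G_m$ be smooth and bounded. The network is
\begin{equation}\label{eq:network}
\left\{\begin{array}{rcl}
\dd v^\alpha_t&=&\big[g_L(V_L-v^\alpha_t)+c_\alpha(g_t)(V_E-v^\alpha_t)\big]\dd t\,,\\
\dd g^k_t&=&\gamma\big(G_k(\mathbf v_t)-g^k_t\big)\dd t+\dd B^k_t\,.
\end{array}\right.
\end{equation}

\begin{proposition}[A network which cannot be coupled]
For the process \eqref{eq:network} and all $t>0$, $\|\delta_xP_t-\delta_{x'}P_t\|_{TV}\to0$ as $x'\to x$. However, for a dense open set of pairs $(x,x')$, every co-adapted coupling satisfies $\tau=\infty$ almost surely.
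\end{proposition}

\begin{proof}
The voltages stay below $V_E$, and there is no explosion. The variables $w^\alpha=-\ln(V_E-v^\alpha)$ satisfy
\[
\dot w^\alpha=c_\alpha(g)+g_L\big(1-(V_E-V_L)e^{w^\alpha}\big)\,.
\]
Make the invertible linear change of variables
\[
Z_{kk}=\frac{w^{(k,k)}}4\,,\qquad Z_{kl}=Z_{lk}=\frac{w^{(k,l)}-Z_{kk}-Z_{ll}}2\quad(k<l)\,,\qquad Y_k=\frac{w^k-Z_{kk}}2\,.
\]
Then $(g,Y,Z)$ solves an equation of the form \eqref{eq:counter}. The first claim follows from H\"ormander's theorem, and the second from Theorem~\ref{thm:three}.
\end{proof}

\section{Conclusion}

With one noise, the coupling method needs no structure beyond H\"ormander's condition, and Kendall's conjecture holds. With three noises or more, the conjecture is false, and the ergodicity of a hypoelliptic diffusion no longer guarantees that a good co-adapted coupling exists.

Several questions remain. We do not settle the case of two noises: Lemma~\ref{lem:iso} gives no obstruction there, while Step 4 of Proposition~\ref{prop:steer} would require a planar Brownian motion to hit a point. The rank $150$ in Theorem~\ref{thm:carnot} comes from crude estimates, and we do not know the smallest rank for which the driftless conjecture fails. Finally, Theorem~\ref{thm:one} gives a H\"older dependence on the initial distance. It would be useful to identify the models for which a co-adapted coupling achieves the Lipschitz dependence obtained in \cite{HMP} for \eqref{eq:ML}.

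\end{document}
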